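\documentclass[10pt,oneside,a4paper,reqno]{amsart}
\usepackage{amssymb,mathrsfs,geometry}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\def\be{\begin{equation}}
\def\ee{\end{equation}}
\def\T{\mathbb{T}}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\N{\mathbb{N}}
\def\e{\varepsilon}
\def\g{\gamma}
\def\s{\sigma}
\def\D{\Delta}
\def\Ga{\mathscr{G}}
\newcommand{\mean}[1]{\langle#1\rangle}
\newcommand{\mc}[1]{\mathcal{#1}}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\title[Quasi-invariance of Gaussian measures for gKdV]
{Almost sure well-posedness and quasi-invariance of low regularity Gaussian measures for the periodic generalised KdV equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the periodic generalised KdV equation with an arbitrary polynomial nonlinearity and Gaussian initial data with covariance $(-\D)^{-s}$. For every $s>\frac23$ we prove almost sure local well-posedness and quasi-invariance of the measure under the maximal flow, with an explicit density. The solution continues as long as the logarithm of this density stays bounded. The data have Sobolev regularity down to $\frac16$, whereas the deterministic Sobolev theory stops at $\frac12$. The proof rests on a dimension-free estimate for anticipative vector fields on Gaussian space, in which the operator norm replaces the Hilbert--Schmidt norm.
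\end{abstract}

\maketitle

\section{Introduction}

Let $\T:=\R/2\pi\Z$ and let $f$ be a real polynomial of degree $d\geq2$. We study real solutions of the generalised Korteweg--de Vries equation (gKdV)
\be\label{gkdv}
\partial_tu+\partial_x^3u=\partial_xf(u)\,,\qquad u|_{t=0}=u_0\,.
\ee
The average $\mean u$ over $\T$ is conserved and can be absorbed into $f$, so we assume that it vanishes. With $P_N$ the projection on the frequencies $|n|\leq N$, the Galerkin approximation of \eqref{gkdv} is
\be\label{galerkin}
\partial_tu^N+\partial_x^3u^N=P_N\partial_xf(u^N)\,,\qquad u^N|_{t=0}=P_Nu_0\,.
\ee
The datum is distributed according to the law $\g_s$ of the series
$$
\sum_{n\neq0}\frac{g_n}{|n|^s}\,e^{inx}\,,
$$
where $\{g_n\}_{n>0}$ are independent standard complex Gaussians and $g_{-n}=\overline{g_n}$. If $s>\frac12$, then $\g_s$-almost every $u_0$ lies in the H\"older space $C^\s(\T)$ for all $\s<s-\frac12$ and does not lie in $H^{s-\frac12}(\T)$.

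Our first result solves the Cauchy problem for these data. We set $J_k:=(1-k^{-2}\partial_x^2)^{-1}$.

\begin{theorem}\label{th:lwp}
Let $s>\frac23$. There are $c,C>0$ and, for each $T\in(0,1)$, a set $\Sigma_T$ with $\g_s(\Sigma_T)\geq1-C\exp(-T^{-c})$ such that the following holds for $u_0\in\Sigma_T$ and all $\s\in(0,s-\frac12)$.

The sequence $u^N$ converges in $C([-T,T];C^\s)$ to a distributional solution $u$ of \eqref{gkdv}. For every $k\in\N$ the $H^2$ solution of \eqref{gkdv} with datum $J_ku_0$ exists on $[-T,T]$, and these solutions converge to $u$ in the same space as $k\to\infty$.
\end{theorem}

Our second result describes the maximal flow and its action on $\g_s$. We fix a smooth even function $\chi$ with $\chi(\xi)=1$ for $|\xi|\leq1$ and $\chi(\xi)=0$ for $|\xi|\geq2$.

\begin{theorem}\label{th:qi}
Let $s>\frac23$ and $\s\in(0,s-\frac12)$. For $\g_s$-almost every $u_0$ there are $T_\pm\in(0,\infty]$, a solution $u(t)=\Phi_tu_0$ of \eqref{gkdv} in $C((-T_-,T_+);C^\s)$ and a continuous function $t\mapsto\D_t(u_0)$ with the following properties. Let $\mc D_t:=\{u_0:-T_-<t<T_+\}$.
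\begin{enumerate}
\item[(i)] On $\mc D_t$ the sequence $u^N$ converges to $u$ in measure in $C([0,t];C^\s)$, and almost surely
\be\label{Delta}
\D_t(u_0)=\lim_{j\to\infty}\frac12\sum_{n\neq0}\chi(2^{-j}n)|n|^{2s}\big(|u(t,n)|^2-|u_0(n)|^2\big)\,.
\ee
\item[(ii)] Up to null sets, $\Phi_t$ is a bijection of $\mc D_t$ onto $\mc D_{-t}$ with inverse $\Phi_{-t}$, and
\be\label{density}
\g_s(\Phi_t(A))=\int_Ae^{-\D_t(u_0)}\g_s(du_0)\qquad\text{for all Borel }A\subset\mc D_t\,.
\ee
\item[(iii)] Almost surely, $T_+<\infty$ implies $\sup_{0\leq t<T_+}\D_t(u_0)=+\infty$, and likewise for $T_-$.
\end{enumerate}
\end{theorem}

No condition is imposed on the size of the data or on the sign and degree of $f$. For $f(u)=u^d$ the scaling critical exponent is $\frac12-\frac2{d-1}$, so the theorems cover supercritical data when $d\geq8$.

For $d\leq3$ the equation is completely integrable, and our interest lies in $d\geq4$. In that case \eqref{gkdv} is locally well-posed in $H^{1/2}(\T)$, and below this regularity the solution map is not smooth, even after a gauge transformation \cite{CKSTT}. The work on random data has concentrated on $s=1$, which corresponds to the Gibbs measure and barely misses $H^{1/2}$. Invariance of this measure is due to Bourgain \cite{B94} for $d\leq3$, to Richards \cite{Ric} for $d=4$ and to Chapouto and Kishimoto \cite{CK} for all powers, after a weaker result in \cite{ORT}. The Fourier--Lebesgue theory of \cite{CK} gives local solutions on the support of $\g_s$ for $s>1-1/\max(16,4d-4)$. Quasi-invariance was obtained by Planchon, Tzvetkov and Visciglia \cite{PTV} for measures of integer regularity carried by $H^1$.

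Our starting point is the work of Genovese, Luc\`a and Tzvetkov \cite{GLT}, who used the method of \cite{Tz} to prove quasi-invariance at low fractional regularity for the gauge map of the derivative NLS. They stress that the theorems of Ramer \cite{Ram} and Cruzeiro \cite{Cru} do not reach anticipative maps whose generator is not Hilbert--Schmidt, and that the method does not identify the density. Densities for some dispersive flows were found in \cite{DT,GLT2}. Equation \eqref{gkdv} raises the same issues. For instance, the resonant term $in|u(n)|^2u(n)$ has a Hilbert--Schmidt derivative only if $s>\frac34$. There are also two new difficulties. The flow is not known to exist, and the time derivative of the truncated $H^s$ norm is not bounded in $L^2(\g_s)$. We therefore have to construct the flow and control the measure simultaneously.

We split the vector field into the Gaussian divergence of an antisymmetric operator and a part with values in the Cameron--Martin space. Fields of the first kind are the tangent processes of \cite{HUZ,MZ}. By the rotation argument of Pisier \cite{Pis}, we show that their action on polynomials with values in \emph{any} normed space is controlled by the operator norm alone. Observables can then be expanded along the flow to arbitrary order, using estimates for a single interaction only. One such observable is the logarithm of the density. Another is the linearised vector field, which governs stability.

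Several ingredients have precedents. Treating the time oscillations of KdV by rough integration goes back to Gubinelli \cite{Gub}, and closing an expansion of observables with an a priori bound is in the spirit of \cite{BG}. Induction on the frequency cut-off and random tensor estimates are used as in \cite{Bri,DNY}. The continuation argument is that of Bourgain \cite{B94}, which was applied to quasi-invariant measures in \cite{FT}.

We do not prove that $T_\pm=\infty$ in general. For $s=1$, conservation of the energy gives $\D_t=\mean{F(u_0)}-\mean{F(u(t))}$ with $F'=f$. If $F$ is bounded below, Theorem \ref{th:qi} thus recovers the global flow and the invariant Gibbs measure of \cite{CK}. Nor do we claim that $\frac23$ is optimal. It comes from the divisor bound $N^{2+\e}$ for the number of nontrivial solutions of $n_1+\dots+n_5=a$, $n_1^3+\dots+n_5^3=b$ in a box of size $N$. The heuristic count $N^{1+\e}$ would correspond to $s>\frac12$.

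Section \ref{sect:approx} contains the deterministic stability theory of the truncated equations. In Section \ref{sect:proof} we derive both theorems from one probabilistic statement, Proposition \ref{prop:main}. Its proof occupies the rest of the paper: Section \ref{sect:gauss} treats general polynomial vector fields, Section \ref{sect:L2} contains the counting estimates, and Section \ref{sect:prop} combines them.

\subsection*{Notations}
The measure on $\T$ is normalised, $u(n)$ is the $n$-th Fourier coefficient of $u$, and $E_N$ is the space of real trigonometric polynomials of degree at most $N$ with zero average, equipped with the $L^2$ norm. Linear operators carry the operator norm, and $D$ denotes the differential. We put $S(t):=e^{-t\partial_x^3}$. Dyadic numbers are $1,2,4,\dots$, and $\chi_m(n):=\chi(n/m)-\chi(2n/m)$, so that $\sum_m\chi_m(n)=1$ for $n\neq0$. For $k\in\N\cup\{\infty\}$ we set
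$$
w_k(\xi):=|\xi|^{-s}(1+\xi^2/k^2)^{-1}\,,\qquad J_\infty:=\mathrm{Id}\,.
$$
For a function $F$ from an interval of $[0,1]$ to a normed space we write
$$
|F|_{1/2}:=\sup_{r<t}\frac{\|F_t-F_r\|}{(t-r)^{1/2}}\,,\qquad [F]:=\sup_{r<t}\frac1{(t-r)^{1/2}}\Big\|\int_r^tF_\rho\,d\rho\Big\|\,.
$$
Finally $\|v\|_T:=\sup_{0\leq t\leq T}\|v(t)\|_{L^2}$. Implicit constants may depend on $f$, $s$ and on the small exponent $\e$, but never on $N$ or $k$.

\section{Approximated flow}\label{sect:approx}

Equation \eqref{galerkin} is a Hamiltonian system on $E_N$ which conserves the $L^2$ norm. Hence
$$
\Phi^N_tu_0:=u^N(t)+(\mathrm{Id}-P_N)u_0
$$
is a one parameter group. Let $\D^N_t(u_0):=\frac12\sum_{|n|\leq N}|n|^{2s}(|u^N(t,n)|^2-|u_0(n)|^2)$. By Liouville's theorem, for all Borel $\varphi\geq0$,
\be\label{liouville}
\int\varphi(\Phi_t^Nu_0)e^{-\D^N_t(u_0)}\g_s(du_0)=\int\varphi\,d\g_s\,.
\ee

As in \cite{CKSTT} we use the gauge $(\Ga u)(t,x):=u\big(t,x-\int_0^t\mean{f'(u)}\,d\rho\big)$. It replaces the nonlinearity by
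$$
\mc N(u):=\partial_xf(u)-\mean{f'(u)}\partial_xu\,,
$$
whose differential is
$$
\mc L(u)y:=\partial_x(f'(u)y)-\mean{f'(u)}\partial_xy-\mean{f''(u)y}\partial_xu\,.
$$
The function $v^N(t):=S(-t)(\Ga u^N)(t)$ solves
$$
\dot v=X^N_t(v)\,,\qquad X^N_t(v):=S(-t)P_N\mc N(S(t)P_Nv)\,.
$$
We compare different truncations by interpolating between them. For dyadic $N\geq2$, a \emph{field of level $N$} is a vector field on $E_{N'}$ of the form
\be\label{field}
X=X^N+\theta Z\,,\qquad Z:=X^{N'}-X^N\,,\qquad N\leq N'\leq2N\,,\quad0\leq\theta\leq1\,.
\ee
Since $\mean{f'(u)}$ is translation invariant, the field $\mean{f'(u)}\partial_xu$ is divergence free. It is also orthogonal to $u$. So the flow of \eqref{field} preserves the $L^2$ norm and the Lebesgue measure of $E_{N'}$.

For dyadic $m$ let $\Pi_m:=P_{4dm^5}$ and
$$
\mc T_{m,t}(v):=S(-t)\big(\mc L(S(t)P_mv)-\mc L(S(t)P_{m/2}v)\big)S(t)\,,\qquad e^k_m(v):=\frac12\sum_{n\neq0}\frac{\chi_m(n)}{w_k(n)^2}|v(n)|^2\,.
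$$
To a continuous path $v$ on $[0,T]$, $T\leq1$, we associate
\begin{align*}
a_m(v)&:=\sup_t\|(P_m-P_{m/2})S(t)v(t)\|_{L^\infty}\,,& b_m(v)&:=[\Pi_m\mc T_m(v)\Pi_m]\,,\\
c^k_m(v)&:=\sup_t|e^k_m(v(t))-e^k_m(v(0))|\,,& q^k_m&:=a_m+b_m+c^k_m\,.
\end{align*}
These are seminorms of polynomials in $P_{2m}v$, with coefficients bounded by a power of $m$. Hence there is $C_0$ such that, whenever $\|v\|_T,\|v'\|_T\leq R$,
\be\label{lip}
|q^k_m(v)-q^{k'}_m(v')|\lesssim(m+R)^{C_0}\Big(\|P_{2m}(v-v')\|_T+\Big|\frac1k-\frac1{k'}\Big|\Big)\,,
\ee
and the same holds for each of the three summands.

\begin{lemma}\label{lem:Y}
If $v$ is a trajectory of a field $X$ of level $N$, then
$$
[DX(v)]\lesssim A^{2d}\,,\qquad A:=1+\sum_m\big(a_m(v)\log(4m)+b_m(v)\big)\,.
$$
\end{lemma}

\begin{proof}
Since $\mc L(0)=0$ and $v\in E_{N'}$, we have
$$
DX^N(v)=\sum_{m\leq N}P_N\mc T_m(v)P_N\,,\qquad DX^{N'}(v)=\sum_{m\leq2N}P_{N'}\mc T_m(v)P_{N'}\,.
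$$
It remains to estimate $\mc R_m:=\mc T_m(v)-\Pi_m\mc T_m(v)\Pi_m$. Let $u:=S(t)v$ and $V:=f'(P_mu)-f'(P_{m/2}u)$. We have $\|P_Mu\|_{L^\infty}\leq A$ for every dyadic $M$. Together with the equation this gives
$$
\|V\|_{L^2}\lesssim A^da_m(v)\,,\qquad\|\partial_tV\|_{L^2}\lesssim A^{2d}m^3\,.
$$
The last term of $\mc L$ does not contribute to $\mc R_m$. The nonzero matrix entries of $\mc R_m$ are therefore
$$
inV(t,j)e^{-it(n^3-n'^3)}\,,\qquad j=n-n'\,,\quad0<|j|\leq dm\,,\quad|n|\geq3dm^5\,,
$$
and here $|n^3-n'^3|\gtrsim n^2|j|$. Let $h:=t-r$ and $\alpha_j:=|V(r,j)|+|V(t,j)|+h^{-1}\int_r^t|V(\rho,j)|\,d\rho$. Estimating directly or integrating by parts, the integral of an entry over $[r,t]$ is
$$
\lesssim\alpha_j|n|\min\Big(h,\frac1{n^2|j|}\Big)+\frac{hA^{2d}m^3}{|n|}\lesssim h^{1/2}\Big(\frac{\alpha_j}{|j|^{1/2}}+\frac{A^{2d}}{m^2}\Big)\,.
$$
Summing over the diagonals $j$ by Cauchy--Schwarz, we get $[\mc R_m]\lesssim A^da_m(v)\log(4m)+A^{2d}m^{-1}$. We conclude by summing over $m$.
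\end{proof}

The next statement is Young's inequality at the endpoint, where a logarithm is lost.

\begin{lemma}\label{lem:young}
Let $N\geq2$, let $\Lambda_t$ be a continuous family of operators between Banach spaces with $[\Lambda]\leq Y$ and $\sup_t\|\Lambda_t\|\leq N^\ell Y$, and let $|y|_{1/2}<\infty$. Then for $r<t$
$$
\Big\|\int_r^t\Lambda_\rho y_\rho\,d\rho\Big\|\leq Y\|y_r\|(t-r)^{1/2}+C_\ell Y|y|_{1/2}(t-r)\log N\,.
$$
\end{lemma}

\begin{proof}
Divide $[r,t]$ into $2^j$ equal intervals. Let $I_j$ be the integral obtained by freezing $y$ at the left end of each of them. Then $\|I_0\|\leq Y\|y_r\|(t-r)^{1/2}$ and $\|I_{j+1}-I_j\|\leq Y|y|_{1/2}(t-r)$. The true integral differs from $I_j$ by at most $N^\ell2^{-j/2}Y|y|_{1/2}(t-r)$. Take $2^j\simeq N^{2\ell}$.
\end{proof}

\begin{lemma}\label{lem:stab}
There are integers $C_1,C_2\geq4$, depending only on $f$, with the following property. Let $\kappa\in(0,\frac13)$, let $N$ be large and $\eta:=N^{-C_1}$. Let $v$ be a trajectory on $[0,T]$ of a field $X$ of level $N$, and $\tilde v$ a trajectory of $X$ or of $X+\eta Z$. Assume
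$$
\|v(0)\|_{L^2}\leq N\,,\quad\|\tilde v(0)-v(0)\|_{L^2}\leq\frac\eta N\,,\quad[Z(v)]\leq N^{-3\kappa}\,,\quad C_2(1+[DX(v)])^2T\leq\kappa\,.
$$
Then $\|\tilde v-v\|_T\leq\eta N^{-\kappa}$.
\end{lemma}

\begin{proof}
On the ball of radius $2N$, the first two differentials of $X$ and $Z$ are $O(N^\ell)$, with $\ell=\ell(f)$. Take $C_1\geq\ell+1$ and set $y:=\tilde v-v$, $Y:=1+[DX(v)]$. As long as $\|y\|_{L^2}\leq\eta$, we have
$$
\dot y=DX(v)y+h\,,\qquad[h]\lesssim\eta N^{-3\kappa}+N^\ell\eta^2\lesssim\eta N^{-3\kappa}\,.
$$
Let $I$ be an interval of length at most $\rho:=(CY\log N)^{-2}$, with $C=C(\ell)$ large. By Lemma \ref{lem:young} we have $|y|_{1/2}\leq2Y(\sup_I\|y\|_{L^2}+[h])$ on $I$. Thus $\|y\|_{L^2}+[h]$ grows across $I$ by a factor at most $\exp(4Y\rho^{1/2})$. Iterating over $1+T/\rho$ intervals,
$$
\|y(t)\|_{L^2}\lesssim N^{C_2Y^2T}\big(\|y(0)\|_{L^2}+[h]\big)\lesssim\eta N^{-2\kappa}\,.
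$$
A continuity argument completes the proof.
\end{proof}

\section{Proof of Theorems \ref{th:lwp} and \ref{th:qi}}\label{sect:proof}

The following proposition is proved in Section \ref{sect:prop}. Its hypothesis \eqref{stop} bounds the transported density by $N$, and its conclusion will allow us to improve that bound.

\begin{proposition}\label{prop:main}
Let $s>\frac23$. There is $\beta\in(0,\frac16)$ such that for every $\e>0$ there are $c,C>0$ with the following property. Let $X$ be a field of level $N$, let $k\in\N\cup\{\infty\}$, and let $v$ be the trajectory of $X$ with $v(0)=P_{N'}J_ku_0$. For $u_0$ outside a set of $\g_s$-measure at most $C\exp(-N^c)$, on every interval $[0,T]\subset[0,1]$ for which
\be\label{stop}
\sum_mc^k_m(v)\leq\log N
\ee
we have, for all $m$,
\be\label{good}
a_m(v)\leq N^\e m^{1/2}w_k(m)\,,\qquad b_m(v)+c^k_m(v)\leq N^\e m^{-\beta}\,,\qquad[Z(v)]\leq N^{\e-\beta}\,.
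\ee
\end{proposition}

\begin{proof}[Proof of Theorem \ref{th:lwp}]
By the symmetry $(t,x)\mapsto(-t,-x)$ it suffices to consider positive times. Set
$$
\kappa:=\frac\beta4\,,\qquad\delta:=\frac\kappa{2C_0+2}\,,\qquad\e_0:=\frac{\beta\delta}2\,.
$$
Call a trajectory as in Proposition \ref{prop:main} \emph{admissible} if $\theta\in N^{-C_1}\Z$ and either $k\leq(2N)^{C_1}$ or $k=\infty$. The number of admissible trajectories of level $N$ is polynomial in $N$.

Let $N_0$ be a large dyadic number. Let $\Sigma$ be the set of $u_0$ with $\|u_0\|_{L^2}\leq N_0^\delta$ for which the conclusion of Proposition \ref{prop:main}, with $\e=\e_0$, holds for all admissible trajectories of all levels $N\geq N_0$. Its complement has measure $\lesssim\exp(-N_0^c)$. By the Borel--Cantelli lemma we may also assume that, for each $\e>0$, the conclusion holds at all sufficiently large levels. We prove the theorem for $u_0\in\Sigma$ and $T\leq N_0^{-C_3}$, with $C_3$ a large constant. This is enough.

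Fix $k\in\N\cup\{\infty\}$. For dyadic $M\geq N_0$ let $k_M:=k$ if $k\leq M^{C_1}$, and $k_M:=\infty$ otherwise. Let $z^M$ be the trajectory of $X^M$ starting from $P_MJ_{k_M}u_0$. We show by induction that $z^M$ satisfies \eqref{good} at level $M$ on $[0,T]$ and that
\be\label{ind}
\|P_Mz^{2M}-z^M\|_T\leq2M^{-\kappa}\,.
\ee
Assume this for $N_0\leq M<N$.

\smallskip
\noindent$\bullet$ \emph{Bounds near $z^N$.} Let $v$ be an admissible trajectory of level $N$, with parameter $k'\in\{k_N,k_{2N}\}$, such that
\be\label{near}
\|P_Nv-z^N\|_T\leq2N^{-\kappa}\,.
\ee
We claim that $v$ satisfies \eqref{stop} on $[0,T]$, as well as the assumptions made on $v$ in Lemma \ref{lem:stab}. By \eqref{ind} and \eqref{near},
\be\label{chain}
\|P_Mv-z^M\|_T\lesssim M^{-\kappa}\,,\qquad N_0\leq M\leq N\,.
\ee
We distinguish three ranges of $m$.

Let $m<N_0^\delta$. If $C_3$ is large, $z^{N_0}$ moves by at most $N_0^{-\kappa}$ on $[0,T]$, so that $\|P_{N_0}(v-v(0))\|_T\lesssim N_0^{-\kappa}$. Comparing $v$ with the constant paths $0$ and $v(0)$ by \eqref{lip}, we get $q_m^{k'}(v)\lesssim N_0^{\kappa/2}$ and $c_m^{k'}(v)\lesssim N_0^{-\kappa/2}$.

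Let $N_0^\delta\leq m<N^\delta$. Choose the dyadic $M\in[N_0,N)$ with $M^\delta\leq m<(2M)^\delta$. Then $2m\leq M$ and $|1/k'-1/k_M|\leq1/M$. Using \eqref{good} for $z^M$, \eqref{lip} and \eqref{chain},
$$
q^{k'}_m(v)\lesssim M^{\e_0}m^{-\beta}+m^{C_0}M^{-\kappa}\lesssim m^{-\beta/2}\,.
$$

Let $m\geq N^\delta$. On any interval $[0,T']\subset[0,T]$ on which \eqref{stop} holds, \eqref{good} gives $q^{k'}_m(v)\leq2m^{-\beta/2}$.

So \eqref{stop} on $[0,T']$ implies $\sum_mc_m^{k'}(v)\lesssim1$ on $[0,T']$. This sum is continuous in $T'$ and vanishes at $T'=0$. Hence, for $N_0$ large, \eqref{stop} and \eqref{good} hold on $[0,T]$, and
\be\label{decay}
q^{k'}_m(v)\lesssim m^{-\beta/2}\,,\qquad m\geq N_0^\delta\,.
\ee
In particular $[Z(v)]\leq N^{-3\kappa}$, and $[DX(v)]\lesssim N_0^{2d}$ by Lemma \ref{lem:Y}. The claim follows if $C_3>4d$.

\smallskip
\noindent$\bullet$ \emph{The inductive step.} The claim applies to $z^N$ itself. If $k_N\neq k_{2N}$, then $k>N^{C_1}$ and
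$$
\|P_N(J_{k_{2N}}-J_{k_N})u_0\|_{L^2}\leq N^{3-2C_1}\leq\eta/N\,.
$$
By Lemma \ref{lem:stab}, the trajectory of $X^N$ starting from $P_NJ_{k_{2N}}u_0$ therefore stays within $N^{-\kappa}$ of $z^N$. Now fix $N'\in[N,2N]$ and let $v_\theta$ be the trajectory of \eqref{field} starting from $P_{N'}J_{k_{2N}}u_0$. We have just shown that $\|P_Nv_0-z^N\|_T\leq N^{-\kappa}$. Applying alternately the claim and Lemma \ref{lem:stab}, we get
$$
\|v_\theta-v_0\|_T\leq\theta N^{-\kappa}\,,\qquad\theta=\eta,2\eta,\dots,1\,.
$$
Thus $v_1$ satisfies \eqref{near}. For $N'=2N$ this is \eqref{ind} with $M=N$. For $k=\infty$ it also shows that every $v^{N'}$, $N'\geq N_0$, satisfies \eqref{stop}, \eqref{chain} and \eqref{decay}.

\smallskip
\noindent$\bullet$ \emph{Convergence.} Let $v$ be $z^N$, or $v^{N'}$ if $k=\infty$. For every $\e'>0$ we have
\be\label{reg}
a_m(v)\leq C(u_0,\e')\,m^{\frac12+\e'}w_k(m)\,,
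\ee
uniformly in $N$, $N'$ and $k$. Indeed, fix an integer $B\geq(s+2)/\kappa$ and put $\e=\e'/B$. We may assume that $m$ is large and $m\leq2N$. If $N\leq m^B$ we apply \eqref{good} to $v$. Otherwise we apply it to $z^M$ with $M=m^B$, and use that $|a_m(v)-a_m(z^M)|\lesssim m^{1/2}M^{-\kappa}$ by \eqref{chain}. In both cases we use $w_{k_M}(m)\lesssim w_k(m)$ for $m\leq2M$.

By \eqref{chain} each Fourier coefficient of $v$ converges uniformly in time as $N\to\infty$. With \eqref{reg}, it follows that $S(t)v$ converges in $C([0,T];C^\s)$, for all $\s<s-\frac12$, to a solution $\tilde u_k$ of the gauged equation with datum $J_ku_0$. Since $z^M$ does not depend on $k$ when $k>M^{C_1}$, the same two estimates give $\tilde u_k\to\tilde u_\infty$ in these spaces. The translations defining $\Ga$ converge uniformly, so all these limits persist after undoing the gauge. For finite $k$, \eqref{reg} shows that $\Ga^{-1}\tilde u_k\in C([0,T];H^2)$. In this class solutions are unique, by the $L^2$ energy estimate for differences.
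\end{proof}

We record a by-product. We have $\D^N_t=\sum_m\big(e^\infty_m(v^N(t))-e^\infty_m(v^N(0))\big)$. By \eqref{decay}, for $u_0\in\Sigma_T$ the limit \eqref{Delta} exists and $\D_t^N$ converges to it, uniformly on $[-T,T]$.

\begin{proof}[Proof of Theorem \ref{th:qi}]
Let $\mc X$ be the closure of $\bigcup_NE_N$ in $C^\s$. It is separable, and $P_Nu_0\to u_0$ in $\mc X$ almost surely. For rational $t>0$, consider the sets on which $(\Phi^N_r,\D^N_r)_{r\in[0,t]}$ converges in measure in $C([0,t];\mc X\times\R)$. They are stable under countable unions, so up to null sets there is a largest one. Let $T_+(u_0)$ be the supremum of the $t$ for which $u_0$ belongs to it. Define $T_-$ likewise and call the limit $(\Phi_r,\D_r)$. Then $\Phi_tu_0$ solves \eqref{gkdv}. Since $\mc D_t\supset\Sigma_{2|t|}$ up to null sets for $0<|t|<\frac12$, we have $T_\pm>0$ almost surely.

Fatou's lemma in \eqref{liouville} gives
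\be\label{fatou}
\int_{\mc D_t}\varphi(\Phi_tu_0)e^{-\D_t(u_0)}\g_s(du_0)\leq\int\varphi\,d\g_s
\ee
for bounded continuous $\varphi\geq0$ on $\mc X$, and hence for all Borel $\varphi\geq0$. In particular the preimage under $\Phi_t$ of a null set is null.

We next show that, for $t,h\in\R$, on the set $\{u_0\in\mc D_t:\Phi_tu_0\in\mc D_h\}$
\be\label{comp}
(\Phi^N_{t+r},\D^N_{t+r})_{r\in[0,h]}\longrightarrow(\Phi_r\circ\Phi_t,\ \D_t+\D_r\circ\Phi_t)_{r\in[0,h]}\quad\text{in measure}.
\ee
Write $\Psi^N:=(\Phi^N_r,\D^N_r)_{r\in[0,h]}$ and let $\Psi$ be its limit on $\mc D_h$. We must prove that $\Psi^N\circ\Phi_t^N\to\Psi\circ\Phi_t$, and we may restrict to $\{\D_t<L\}$. By Lusin's theorem, choose a compact $\mc K\subset\mc D_h$ on which $\Psi$ is continuous, and an open $\mc U\supset\mc K$, with $\g_s(\mc D_h\setminus\mc K)+\g_s(\mc U\setminus\mc K)\leq\e$. By \eqref{liouville} we have $\g_s(\Phi^N_t\in B,\ \D^N_t\leq L)\leq e^L\g_s(B)$ for all Borel $B$, and by \eqref{fatou} the same holds for the limit. Therefore, outside a set of measure $e^L\e+o(1)$, both $\Phi_tu_0$ and $\Phi^N_tu_0$ lie in $\mc K$, and $\Psi^N$ differs from $\Psi$ by at most $\e$ at the point $\Phi_t^Nu_0$. The continuity of $\Psi$ on $\mc K$ now gives \eqref{comp}.

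We prove (iii). Suppose that $T_+<T$ and $\D_t\leq L$ on $[0,T_+)$. Given $h>0$, choose $j\geq0$ with $jh<T_+\leq(j+1)h$. By \eqref{comp}, almost surely $\Phi_{jh}u_0\notin\mc D_{2h}$. By \eqref{fatou} the set of such $u_0$ has measure at most
$$
(1+T/h)\,e^L\g_s(\mc D_{2h}^c)\lesssim(1+T/h)\,e^L\exp(-(4h)^{-c})\,,
$$
which tends to zero with $h$.

The same estimate shows that for almost every $u_0\in\mc D_t$ there is $j\in\N$ such that $\Phi_{it/j}u_0\in\Sigma_{2|t|/j}$ for all $0\leq i<j$. Formula \eqref{Delta} holds on each of these $j$ steps, and by \eqref{comp} both its sides are additive. This proves (i).

For (ii) let $t>0$, $u_0\in\mc D_t$ and $y:=\Phi_tu_0$. By \eqref{comp}, almost surely
$$
\Phi_{-r}y=\Phi_{t-r}u_0\,,\qquad\D_{-r}(y)=\D_{t-r}(u_0)-\D_t(u_0)\,,\qquad0\leq r<\min(t,T_-(y))\,.
$$
The last expression is bounded in $r$, so (iii) gives $T_-(y)>t$. Thus $y\in\mc D_{-t}$, $\Phi_{-t}y=u_0$ and $\D_{-t}(y)=-\D_t(u_0)$. The case $t<0$ is symmetric. Finally, \eqref{fatou} with $\varphi=1_{\Phi_t(A)}$ gives one inequality in \eqref{density}, and \eqref{fatou} at time $-t$ with $\varphi=1_Ae^{-\D_t}$ gives the other.
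\end{proof}

\section{Anticipative vector fields}\label{sect:gauss}

In this section $H$ is a finite dimensional Euclidean space with standard Gaussian measure $\g$, and $E$ is a finite dimensional normed space. No constant depends on $H$ or $E$. We write $\|\cdot\|_p$ for the norm of $L^p(\g;E)$. For polynomials $G:H\to E$ of degree at most $\ell$ we use the vector valued hypercontractive inequality \cite[Section 3.2]{dlPG}
\be\label{hyper}
\|G\|_p\leq C_\ell\,p^{\ell/2}\|G\|_2\,,\qquad p\geq2\,.
\ee
The Gaussian divergence of a matrix valued polynomial $A(g)$ is the vector field with components $(\nabla^*A)_i:=\sum_j(g_jA_{ij}-\partial_jA_{ij})$. Recall that $A$ is measured in operator norm.

\begin{lemma}\label{lem:vertex}
Let $A$, $B$, $G$ be polynomials of degree at most $\ell$, with values in the antisymmetric operators on $H$, in $H$ and in $E$ respectively. Then
$$
\|DG\cdot(\nabla^*A+B)\|_2\leq C_\ell\big(\|A\|_2+\|B\|_2\big)\|G\|_2\,.
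$$
\end{lemma}

\begin{proof}
Let $g,g'$ be independent with law $\g$, and let $\mathbb E'$ denote integration in $g'$. If $P(g,g')$ is a polynomial, then
$$
\vartheta\longmapsto P(g\cos\vartheta+g'\sin\vartheta,\ g'\cos\vartheta-g\sin\vartheta)
$$
is a trigonometric polynomial with values in $L^p$ and constant norm $\|P\|_p$. Each of its Fourier coefficients has norm at most $\|P\|_p$. Differentiating at $\vartheta=0$ gives
\be\label{rot}
\|D_gP\cdot g'-D_{g'}P\cdot g\|_p\leq C_{\deg P}\|P\|_p\,.
\ee
Set $\Gamma(g):=(\mathbb E'\|DG(g)\cdot g'\|^2)^{1/2}$. Taking $P=G(g)$ in \eqref{rot} we obtain $\|\Gamma\|_4\lesssim\|G\|_4$.

If $Q$ is a contraction on $H$, then $g'$ has the law of $Qg'$ plus an independent centred Gaussian vector. If $b$ is a unit vector, then $b=\mathbb E'(g'\cdot b)g'$. By the Jensen and Cauchy--Schwarz inequalities, for each $g$,
$$
\big(\mathbb E'\|DG\cdot Ag'\|^2\big)^{1/2}\leq\|A\|\,\Gamma\,,\qquad\|DG\cdot B\|\leq\|B\|\,\Gamma\,.
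$$
Now take $P=DG(g)\cdot A(g)g'$. Since $\sum_{i,j}A_{ij}\partial_i\partial_jG=0$ by antisymmetry,
$$
\mathbb E'\big(D_gP\cdot g'-D_{g'}P\cdot g\big)=\sum_{i,j}\big(\partial_j(A_{ij}\partial_iG)-g_jA_{ij}\partial_iG\big)=-DG\cdot\nabla^*A\,.
$$
Hence \eqref{rot} gives $\|DG\cdot\nabla^*A\|_2\lesssim\|P\|_2\leq\|A\|_4\|\Gamma\|_4$. Also $\|DG\cdot B\|_2\leq\|B\|_4\|\Gamma\|_4$, and we conclude by \eqref{hyper}.
\end{proof}

The next result transfers a bound on time oscillations from a fixed Gaussian vector to the nonlinear trajectory. For a time dependent polynomial, $[\,\cdot\,]_\g$ denotes the seminorm $[\,\cdot\,]$ computed with the norm $\|\cdot\|_2$.

\begin{proposition}\label{prop:abstract}
Let $\e>0$, $\ell\in\N$, $N\geq2$. Let $A_t$, $B_t$, $F_t$ be polynomials as in Lemma \ref{lem:vertex}, continuous in $t\in[0,1]$, such that
$$
[A]_\g+[B]_\g\leq N^\e\,,\qquad[F]_\g\leq1\,,\qquad\|A_t\|_2+\|B_t\|_2+\|F_t\|_2\leq N^\ell\,.
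$$
Let $g(t)$ be a random trajectory of $\nabla^*A_t+B_t$, defined up to a random time $\tau\leq1$, such that
\be\label{law}
\mathbb P(t\leq\tau,\ g(t)\in\cdot\,)\leq N\g\qquad\text{for all }t\,.
\ee
Then $[F(g)]\leq N^{3\e}$ on $[0,\tau]$ with probability at least $1-C\exp(-N^c)$, where $c,C>0$ depend only on $\e$ and $\ell$.
\end{proposition}

\begin{proof}
Let $\Lambda_tG:=DG\cdot(\nabla^*A_t+B_t)$. By Lemma \ref{lem:vertex}, as an operator between spaces of polynomials of bounded degree with the norm $\|\cdot\|_2$, it satisfies $[\Lambda]\lesssim N^\e$ and $\|\Lambda_t\|\lesssim N^\ell$. Fix $r<t$ with $t-r\leq N^{-4\e}$, and define polynomials depending on $\rho\in[r,t]$ by
$$
G^0_\rho:=\int_\rho^tF_{\rho'}\,d\rho'\,,\qquad G^{j+1}_\rho:=\int_\rho^t\Lambda_{\rho'}G^j_{\rho'}\,d\rho'\,.
$$
Since $G_t^j=0$, Lemma \ref{lem:young} gives $|G^{j+1}|_{1/2}\leq C_jN^\e(t-r)^{1/2}(\log N)|G^j|_{1/2}$. Therefore
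$$
\|G^j_\rho\|_2\leq C_j(N^{-\e}\log N)^j(t-r)^{1/2}\,.
$$
Fix an integer $J>\ell/\e$, so that $\|\Lambda_\rho G^J_\rho\|_2\lesssim(t-r)^{1/2}$. The derivative of $\sum_{j\leq J}G^j_\rho(g(\rho))$ telescopes, and on $\{t\leq\tau\}$ we find
$$
\int_r^tF_\rho(g(\rho))\,d\rho=\sum_{j=0}^JG^j_r(g(r))+\int_r^t(\Lambda_\rho G^J_\rho)(g(\rho))\,d\rho\,.
$$
On the right, deterministic polynomials of bounded degree are evaluated on the trajectory at a single time. Hence \eqref{law} and \eqref{hyper} bound the $L^p(\mathbb P)$ norm on $\{t\leq\tau\}$ by $Cp^CN^{1/p}(t-r)^{1/2}$. Subdividing longer intervals, we obtain for all $r<t$
$$
\Big\|1_{\{t\leq\tau\}}\int_r^tF_\rho(g(\rho))\,d\rho\Big\|_{L^p(\mathbb P)}\lesssim p^CN^{\frac1p+2\e}(t-r)^{1/2}\,.
$$
Take $p\simeq N^c$ with $c$ small. By Markov's inequality and a union bound, with the required probability the integral has norm at most $N^{5\e/2}(t-r)^{1/2}$ for all $r<t\leq\tau$ in the grid $N^{-4\ell-4}\Z$. In the same way, \eqref{law} and \eqref{hyper} give $\|F(g)\|_{L^4([0,\tau];E)}\leq N^{\ell+1}$ with the required probability. By H\"older's inequality the integral is then at most $(t-r)^{1/2}$ whenever $t-r\leq N^{-4\ell-4}$. The two bounds together prove the statement.
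\end{proof}

\section{$L^2(\g_s)$-estimates}\label{sect:L2}

We consider tuples of integers $(n_j)$ of bounded length with zero sum, and we set $\Omega:=\sum_jn_j^3$. At most one entry is allowed to vanish. A \emph{pair} consists of two entries with zero sum. We denote by $L_1\geq L_2\geq\dots$ the numbers $\max(|n_j|,1)$ in decreasing order, with $L_j:=1$ beyond the length of the tuple. Note that $L_1\simeq L_2$ and $|\Omega|\lesssim L_1^2L_3$.

\begin{lemma}\label{lem:count}
\textup{(i)} If a nonzero tuple has no pair and $|\Omega|\ll L_1^2$, then it has at least four entries, $L_3\simeq L_4$ and $L_1^2\lesssim L_3^2L_5$.

\textup{(ii)} Let $K\geq1$. Consider two or three integers in $[-M,M]$, with no pair, whose sum is prescribed and whose cubes have sum in a prescribed interval of length $2K$. The number of solutions is $\lesssim K^{1/2}$ for two integers and $\lesssim KM^\e$ for three.
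\end{lemma}

\begin{proof}
(i) Let $m_1,m_2,\dots$ be the entries ordered by decreasing size. With three entries we would have $|\Omega|=3|m_1m_2m_3|\gtrsim L_1^2$. With more, $\Omega=3m_1m_2m_3+O(L_1^2L_4)$, which excludes $L_4\ll L_3$. Put $a:=|m_1+m_2|\geq1$. Then $|m_1^3+m_2^3|\gtrsim L_1^2a$, while the other cubes have sum $O(L_3^2(a+L_5))$. This excludes $L_3^2L_5\ll L_1^2$.

(ii) For two integers use $4(a^3+b^3)=(a+b)\big((a+b)^2+3(a-b)^2\big)$. For three use the identity $(a+b+c)^3-a^3-b^3-c^3=3(a+b)(b+c)(c+a)$, whose right side is nonzero, and the divisor bound.
\end{proof}

We write $\nu_i:=\#\{j\neq i:n_j=-n_i\}$, and we denote Wick products by colons.

\begin{lemma}\label{lem:op}
Let $l,\ell\in\N$. Let $h(n_0,\dots,n_l)$ be supported on tuples with zero sum, $|n_j|\lesssim N^\ell$ and $n_j\neq0$ for $j\neq1$. Assume
\be\label{kernel}
|h|\lesssim\big(1+|n_0|1_{\{\nu_0\neq1\}}\big)\prod_{j\geq2}|n_j|^{-2/3}\,.
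\ee
Then the random matrix
$$
M_t(n_0,n_1):=\sum_{n_2,\dots,n_l}e^{it\Omega}\,h(n_0,\dots,n_l):\!g_{n_2}\cdots g_{n_l}\!:
$$
satisfies $[M]_\g\lesssim N^\e$ for every $\e>0$. The same holds with ordinary products in place of Wick products.
\end{lemma}

\begin{proof}
An ordinary product is a sum of Wick products, whose kernels are obtained by summing $h$ over pairs $(n,-n)$ of entries of index at least $2$. This does not change $\Omega$. It also preserves \eqref{kernel}, because $\sum_n|n|^{-4/3}<\infty$, and $\nu_0$ changes only when $n=\pm n_0$, in which case $|n_0||n|^{-4/3}\leq1$. So it suffices to treat Wick products.

We have $|\int_r^te^{i\rho\Omega}d\rho|\lesssim\min(t-r,|\Omega|^{-1})$. Decompose dyadically in $\max(|\Omega|,(t-r)^{-1})$. It then suffices to consider a time independent kernel satisfying \eqref{kernel} and supported in $|\Omega|\leq K$, $K\geq1$, and to bound the $\|\cdot\|_2$ norm of its matrix by $N^\e K^{1/2}$.

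We use the random tensor estimate \cite{DNY}, in the form which follows from decoupling and $l-1$ applications of the noncommutative Khintchine inequality (see \cite{Bri2}). It bounds this norm by
$$
N^\e\max_{I,I'}\|h\|_{\ell^2(n_{I'})\to\ell^2(n_I)}\,,
$$
where $I,I'$ run over the partitions of $\{0,\dots,l\}$ with $0\in I$ and $1\in I'$. We fix a partition and call $I,I'$ its sides. The indices $j\geq2$ are called Gaussian. At a logarithmic cost we restrict to $\max(|n_j|,1)\simeq N_j$ and prescribe which entries form pairs. By Schur's test the squared norm is at most $\mc S\sup|h|^2$. Here $\mc S$ is the product, over the two sides, of the maximal number of choices for the entries on that side when those on the other side are given. We must show
\be\label{schur}
\mc S\sup|h|^2\lesssim N^\e K\,.
\ee
On each side the non-Gaussian entry is determined by the zero sum condition, so $\mc S\lesssim\prod_{j\geq2}N_j$. This proves \eqref{schur} if $\nu_0=1$ or $K\gtrsim N_0^2$.

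\smallskip
\noindent$\bullet$ \emph{Case $\nu_0\geq2$.} The entries equal to $-n_0$ cost nothing in $\mc S$. Indeed, if one of them lies in $I'$ it determines $n_0$, and otherwise the zero sum condition determines $(1-\nu_0)n_0$. If only one of them is Gaussian, then $\nu_0=2$ and $n_1=-n_0$. The remaining entries are then Gaussian and have sum $n_0$, so the largest has size $\gtrsim N_0$, and it is determined by the zero sum condition. In every case two Gaussian entries of size $\gtrsim N_0$ cost nothing. Hence $\mc S\sup|h|^2\lesssim N_0^{2-8/3}\leq1$.

\smallskip
\noindent$\bullet$ \emph{Case $\nu_0=0$, $K\ll N_0^2$.} Remove a maximal family of disjoint pairs. A pair of size $L$ contributes $O(L)$ to $\mc S$ and $O(L^{-4/3})$ to $|h|^2$, so it can be ignored. The remaining tuple contains $n_0$, has no pair and has the same $\Omega$. Let $L_1\geq L_2\geq\dots$ be its sizes. Lemma \ref{lem:count}(i) applies to it. At most two of its entries are non-Gaussian, so its contribution to $|h|^2$ is
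\be\label{weight}
\lesssim L_1^2\prod_{j\geq3}L_j^{-4/3}\,.
\ee
Suppose that the four largest entries are divided between the sides as $2+2$ or $3+1$. Choosing the smaller entries freely and applying Lemma \ref{lem:count}(ii) to the large ones, we get $\mc S\lesssim N^\e K\prod_{j\geq5}L_j$. Therefore
$$
\mc S\sup|h|^2\lesssim N^\e K\,L_1^2L_3^{-8/3}L_5^{-1/3}\lesssim N^\e K\,(L_5/L_3)^{2/3}\leq N^\e K\,.
$$
Suppose instead that they all lie on one side. Let $L_*$ be the size of the non-Gaussian entry on the other side, with $L_*:=1$ if that entry has been removed. Now the fourth largest entry is chosen freely, while the entry of size $L_*$ is determined by the zero sum condition. So the bound for $\mc S$ is multiplied by $L_4/L_*$. On the other hand \eqref{weight} improves by the factor $(L_*/L_1)^{4/3}$. The product of the two factors is at most one, and \eqref{schur} follows.
\end{proof}

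The last estimate controls the variation of the Sobolev norm. The cancellation \eqref{psi} is of the kind used in the $I$-method \cite{CKSTT03}.

\begin{lemma}\label{lem:energy}
Let $s>\frac23$. There is $\beta>0$ with the following property. Let $w=w_k$ and $\Psi:=\sum_j\lambda(n_j)$, where either $\lambda(\xi)=\xi w(\xi)^{-2}\chi_m(\xi)$, or $\lambda(\xi)=\xi w(\xi)^{-2}$ and $m=1$. Then for $0\leq r<t\leq1$ and $l\leq d$
$$
\sum_{\substack{n_0+\dots+n_l=0\\n_j\neq0}}\Psi^2\prod_{j=0}^lw(n_j)^2\,\Big|\int_r^te^{i\rho\Omega}d\rho\Big|^2\lesssim m^{-2\beta}(t-r)\,.
$$
\end{lemma}

\begin{proof}
The function $\lambda$ is odd and $|\lambda'(\xi)|+|\xi\lambda''(\xi)|\lesssim w(\xi)^{-2}$. Moreover $w^{-2}$ is increasing in $|\xi|$ and doubling. All this is uniform in $k$ and $m$. We claim that
\be\label{psi}
|\Psi|\lesssim w(L_1)^{-2}\big(L_1^{-2}|\Omega|+L_5\big)\,.
\ee
Keep the three largest entries $a,b,c$, with $|a|=L_1$, and replace all the others by $e:=-a-b-c$. This changes $\Psi$ by $O(w(L_1)^{-2}L_5)$ and $\Omega$ by $O(L_1^2L_5)$. For the new tuple $|\Omega|=3|a+b||a+c||a+e|$. Relabel $b,c,e$ so that $|a+b|\leq|a+c|\leq|a+e|$. The three sums add up to $2a$, so $|a+e|\gtrsim L_1$. If $|a+c|\geq L_1/10$, we use $|\Psi|\lesssim w(L_1)^{-2}|a+b|$. Otherwise, with $x=a+b$ and $y=a+c$,
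$$
|\Psi|=|\lambda(a)-\lambda(a-x)-\lambda(a-y)+\lambda(a-x-y)|\lesssim w(L_1)^{-2}L_1^{-1}|xy|\,.
$$
In both cases \eqref{psi} follows.

As in the previous proof, it suffices to show that $\sum_{|\Omega|\leq K}\Psi^2\prod_jw(n_j)^2\lesssim Km^{-2\beta}$ for $K\geq1$. Pairs affect neither $\Psi$ nor $\Omega$, and $\sum_nw(n)^4\lesssim1$, so we may assume that there are none. We may also assume $L_1\gtrsim m$, since otherwise $\Psi=0$. Put $s_0:=\min(s,\frac56)$ and fix the dyadic sizes of the entries. By \eqref{psi} each summand is
$$
\lesssim\big(KL_1^{-2}L_3+L_5^2\big)\prod_{j\geq3}L_j^{-2s_0}\,.
$$
There are $O(L_1\prod_{j\geq3}L_j)$ tuples. So the first term contributes $O(KL_1^{1-2s_0})$. If $K\gtrsim L_1^2$, the second contributes $O(L_1L_5^{5-6s_0})=O(KL_1^{4-6s_0})$.

If $K\ll L_1^2$, then $L_3\simeq L_4\gtrsim L_1^{2/3}$ by Lemma \ref{lem:count}(i). Applying Lemma \ref{lem:count}(ii) to the three largest entries, we count $O(KL_1^\e\prod_{j\geq4}L_j)$ tuples. The second term then contributes
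$$
\lesssim KL_1^\e L_3^{1-4s_0}L_5^{3-2s_0}\lesssim KL_1^\e L_3^{4-6s_0}\lesssim KL_1^{\e+\frac23(4-6s_0)}\,.
$$
Since $s_0>\frac23$, we gain a negative power of $L_1$ in every case. We conclude by summing over the dyadic sizes.
\end{proof}

\section{Proof of Proposition \ref{prop:main}}\label{sect:prop}

We decrease $\beta$ so that $\beta<\min(\frac16,s-\frac23)$, and we may assume $N$ large. Let $w:=w_k$, let $W$ be the Fourier multiplier with symbol $w$, and write $v=Wg$. Then $g(0)$ has the standard Gaussian law $\g$ on $H:=E_{N'}$. Let $\tau$ be the largest $T\leq1$ for which \eqref{stop} holds. For $t\leq\tau$ we have
$$
\tfrac12\|g(t)\|_{L^2}^2-\tfrac12\|g(0)\|^2_{L^2}=\sum_m\big(e^k_m(v(t))-e^k_m(v(0))\big)\leq\log N\,.
$$
Since the flow preserves the Lebesgue measure, a change of variables gives \eqref{law}. All the polynomials below have bounded degree and, at fixed time, norm bounded by a fixed power of $N$. So only the seminorms $[\,\cdot\,]_\g$ in Proposition \ref{prop:abstract} need attention.

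\begin{lemma}\label{lem:dec}
We have $W^{-1}X_t(Wg)=\nabla^*A_t+B_t$, with $A_t$ antisymmetric and $[A]_\g+[B]_\g\lesssim N^\e$ for every $\e>0$.
\end{lemma}

\begin{proof}
By linearity it suffices to treat $X^N$ and $X^{N'}$. The argument is the same for both, and we write it for $X^N$. Let $u:=S(t)P_NWg$. Its pointwise variance is bounded, so $f(u)=\sum_{l\leq d}\alpha_l:\!u^l\!:$ with bounded coefficients $\alpha_l$, and similarly for $f'$ and $f''$. The covariance operator of $u$ is $P_NW^2$, so Wick's formula gives
$$
\mc N(u)=\sum_{l\geq1}\alpha_l:\!\big(\partial_x(u^l)-l\mean{u^{l-1}}\partial_xu\big)\!:-\ \partial_xP_NW^2f''(u)\,.
$$
Hence the scalar product of $W^{-1}X^N_t(Wg)$ with $\varphi\in H$ is a linear combination, with bounded real coefficients, of the expressions
\be\label{form}
i\sum e^{it\Omega}\,\lambda_0\prod_{j=0}^lw(n_j)\ \varphi(n_0):\!g_{n_1}\cdots g_{n_l}\!:\,.
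\ee
The sum runs over tuples with zero sum and $0<|n_j|\leq N$, and there are two types:
$$
\text{(a)}\quad\lambda_j=n_jw(n_j)^{-2}(1-\nu_j)\,,\qquad\qquad\text{(b)}\quad\lambda_j=n_j\,.
$$
Let $\Psi:=\sum_j\lambda_j$. In case (b) it vanishes. In case (a) it equals $\sum_jn_jw(n_j)^{-2}$, because the contributions of the two entries of each pair to $\sum_jn_jw(n_j)^{-2}\nu_j$ cancel.

Set $p_j:=|\lambda_j|/\sum_i|\lambda_i|$, with $p_j:=0$ if all the $\lambda_i$ vanish. Then
\be\label{hodge}
\lambda_0=\sum_{j=1}^l(\lambda_0p_j-\lambda_jp_0)+p_0\Psi\,.
\ee
Define $B_t$ by replacing $\lambda_0$ with $p_0\Psi$ in \eqref{form}. Define $A_t$ by the bilinear form
$$
\mean{\varphi\,A_t\psi}:=il\sum e^{it\Omega}(\lambda_0p_1-\lambda_1p_0)\prod_{j=0}^lw(n_j)\ \varphi(n_0)\psi(n_1):\!g_{n_2}\cdots g_{n_l}\!:\,,
$$
which is real and antisymmetric. The operator $\nabla^*$ replaces $\psi$ by $g$ inside the Wick product. By \eqref{hodge} and the symmetry in $n_1,\dots,n_l$, the field \eqref{form} is therefore $\nabla^*A_t+B_t$.

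The Wick isometry and Lemma \ref{lem:energy} give $[B]_\g\lesssim1$. Moreover $|\lambda_0p_1-\lambda_1p_0|\leq2\min(|\lambda_0|,|\lambda_1|)$. Since $w$ decreases in $|n|$ and $w(n)\leq|n|^{-2/3}$, we get
$$
|\lambda_0p_1-\lambda_1p_0|\,w(n_0)w(n_1)\lesssim
\begin{cases}|n_0|1_{\{\nu_0\neq1\}}&\text{in case (a),}\\1&\text{in case (b).}\end{cases}
$$
So the kernel of $A$ satisfies \eqref{kernel}, and Lemma \ref{lem:op} applies.
\end{proof}

By Lemma \ref{lem:dec} and Proposition \ref{prop:abstract}, and since $\e$ is arbitrary, the last two estimates in \eqref{good} follow from
\be\label{static}
[\Pi_m\mc T_m(Wg)\Pi_m]_\g+[De^k_m(Wg)\cdot X(Wg)]_\g\lesssim N^\e m^{-\beta}\,,\qquad[Z(Wg)]_\g\lesssim N^{\e-\beta}\,.
\ee
Only the $O(\log N)$ values $m\leq4N$ matter here, since $q_m^k(v)=0$ for the others.

For a monomial $f(u)=u^l$, the symmetric kernel of $\mc N$ is $-in_0(1-\nu_0)$. The kernel of $\Pi_m\mc T_m(Wg)\Pi_m$ is therefore
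$$
-il\,n_0(1-\nu_0)\prod_{j\geq2}w(n_j)\,,
$$
restricted to $|n_0|,|n_1|\leq4dm^5$ and $m/2<\max_{j\geq2}|n_j|\leq m$. It satisfies \eqref{kernel} with the additional factor $m^{\frac23-s}$. In the same way, we regard $Z(Wg)$ as a matrix with a single column, labelled by an extra entry $n_1=0$. Its kernel vanishes unless some Gaussian entry has size $\gtrsim N$, so it satisfies \eqref{kernel} with the additional factor $N^{\frac23-s}$. Lemma \ref{lem:op} gives the two corresponding bounds in \eqref{static}.

For the remaining bound let again $u=S(t)P_NWg$. The transport term of $\mc N$ does not change $e^k_m$, so
$$
De^k_m(Wg)\cdot X^N_t(Wg)=\sum_l\alpha_l\,\big\langle(\chi_mW^{-2}u)\,\partial_x\!:\!u^l\!:\big\rangle\,,
$$
where $\chi_m$ acts as a Fourier multiplier. The contraction between the two factors is proportional to $\sum_{|n|\leq N}n\chi_m(n)=0$. Each term is thus a Wick polynomial of degree $l+1$. Its symmetrised kernel is a constant multiple of $e^{it\Omega}\Psi\prod_jw(n_j)$, with $\Psi$ as in Lemma \ref{lem:energy}. That lemma and the Wick isometry bound its seminorm by $Cm^{-\beta}$. The same applies to $X^{N'}$, and \eqref{static} is proved.

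It remains to estimate $a_m(v)$ for $m\leq2N$. For fixed $(t,x)$, the variable $(P_m-P_{m/2})S(t)Wg(x)$ is Gaussian under $\g$, with variance $\lesssim m\,w(m)^2$. By \eqref{law},
$$
\g_s\Big(t\leq\tau,\ |(P_m-P_{m/2})S(t)v(t)(x)|>\tfrac12N^\e m^{1/2}w(m)\Big)\lesssim N\exp(-cN^{2\e})\,.
$$
Outside a set of measure $O(\exp(-cN^2))$ we have $\|u_0\|_{L^2}\leq N$. The function under the modulus is then Lipschitz in $(t,x)$ with constant $N^C$. Since $w(m)\gtrsim N^{-s-2}$, a union bound over a grid of polynomial size gives the first estimate in \eqref{good}. This completes the proof of Proposition \ref{prop:main}.\qed

\begin{thebibliography}{99}

\bibitem{BG} I. Bailleul, M. Gubinelli, \emph{Unbounded rough drivers}, Ann. Fac. Sci. Toulouse Math. 26 (2017).

\bibitem{B94} J. Bourgain, \emph{Periodic nonlinear Schr\"odinger equation and invariant measures}, Comm. Math. Phys. 166 (1994).

\bibitem{Bri} B. Bringmann, \emph{Almost sure local well-posedness for a derivative nonlinear wave equation}, Int. Math. Res. Not. (2021).

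\bibitem{Bri2} B. Bringmann, \emph{Invariant Gibbs measures for the three-dimensional wave equation with a Hartree nonlinearity II: dynamics}, J. Eur. Math. Soc. 26 (2024).

\bibitem{CK} A. Chapouto, N. Kishimoto, \emph{Invariance of the Gibbs measures for periodic generalized Korteweg--de Vries equations}, arXiv:2104.07382.

\bibitem{CKSTT03} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Sharp global well-posedness for KdV and modified KdV on $\R$ and $\T$}, J. Amer. Math. Soc. 16 (2003).

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka, T. Tao, \emph{Multilinear estimates for periodic KdV equations, and applications}, J. Funct. Anal. 211 (2004).

\bibitem{Cru} A. B. Cruzeiro, \emph{\'Equations diff\'erentielles sur l'espace de Wiener et formules de Cameron--Martin non-lin\'eaires}, J. Funct. Anal. 54 (1983).

\bibitem{DT} A. Debussche, Y. Tsutsumi, \emph{Quasi-invariance of Gaussian measures transported by the cubic NLS with third-order dispersion on $\T$}, arXiv:2002.04899.

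\bibitem{dlPG} V. H. de la Pe\~na, E. Gin\'e, \emph{Decoupling: from dependence to independence}, Springer, 1999.

\bibitem{DNY} Y. Deng, A. R. Nahmod, H. Yue, \emph{Random tensors, propagation of randomness, and nonlinear dispersive equations}, Invent. Math. 228 (2022).

\bibitem{FT} J. Forlano, L. Tolomeo, \emph{Quasi-invariance of Gaussian measures of negative regularity for fractional nonlinear Schr\"odinger equations}, arXiv:2205.11453.

\bibitem{GLT} G. Genovese, R. Luc\`a, N. Tzvetkov, \emph{Quasi-invariance of low regularity Gaussian measures under the gauge map of the periodic derivative NLS}, J. Funct. Anal. 282 (2022), 109263.

\bibitem{GLT2} G. Genovese, R. Luc\`a, N. Tzvetkov, \emph{Transport of Gaussian measures with exponential cut-off for Hamiltonian PDEs}, arXiv:2103.04408.

\bibitem{Gub} M. Gubinelli, \emph{Rough solutions for the periodic Korteweg--de Vries equation}, arXiv:math/0610006.

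\bibitem{HUZ} Y. Hu, A. S. \"Ust\"unel, M. Zakai, \emph{Tangent processes on Wiener space}, arXiv:math/0110161.

\bibitem{MZ} E. Mayer-Wolf, M. Zakai, \emph{The divergence of Banach space valued random variables on Wiener space}, arXiv:math/0312455.

\bibitem{ORT} T. Oh, G. Richards, L. Thomann, \emph{On invariant Gibbs measures for the generalized KdV equations}, arXiv:1509.06873.

\bibitem{Pis} G. Pisier, \emph{Riesz transforms: a simpler analytic proof of P. A. Meyer's inequality}, S\'eminaire de Probabilit\'es XXII, Lecture Notes in Math. 1321, Springer, 1988.

\bibitem{PTV} F. Planchon, N. Tzvetkov, N. Visciglia, \emph{Modified energies for the periodic generalized KdV equation and applications}, arXiv:2107.01926.

\bibitem{Ram} R. Ramer, \emph{On nonlinear transformations of Gaussian measures}, J. Funct. Anal. 15 (1974).

\bibitem{Ric} G. Richards, \emph{Invariance of the Gibbs measure for the periodic quartic gKdV}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire 33 (2016).

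\bibitem{Tz} N. Tzvetkov, \emph{Quasi-invariant Gaussian measures for one dimensional Hamiltonian PDE's}, arXiv:1506.03672.

\end{thebibliography}

\end{document}
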